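\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}

\newcommand{\sub}{\subseteq}
\newcommand{\sm}{\setminus}
\newcommand{\eps}{\varepsilon}
\newcommand{\mb}[1]{\mathbb{#1}}
\newcommand{\step}[1]{\medskip\noindent\emph{#1.}}

\title{Decompositions into arbitrary graphs and hypergraphs\\ of bounded degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine when a family of graphs of bounded degree decomposes a large complete graph. The graphs may have any sizes, and need not be isomorphic, regular or separable. Every obstruction is visible in the degree sequences together with a bounded number of edges. As consequences, we extend Wilson's theorem on graph designs to all graphs of bounded degree with up to $n$ vertices, and we show that graphs of maximum degree $\Delta$ with at most $n(n-\Delta)/2-O(1)$ edges in total always pack into $K_n$, which is sharp up to the additive constant. The characterisation extends to uniform hypergraphs in which many pairs of vertices lie in exactly one edge, and this gives exact packings of hypergraph trees of bounded degree.
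\end{abstract}

\section{Introduction}

Keevash \cite{K1} proved that a large complete hypergraph can be cut into copies of a fixed clique whenever divisibility allows. In the sequel \cite{K2}, and in the work of Glock, K\"uhn, Lo and Osthus \cite{GKLO}, the clique is replaced by any structure of fixed size. Some applications in \cite{K2}, notably resolvable designs, have pieces that span the host. However, those pieces are disjoint unions of small blocks, and the proof depends on this. Here we remove the restriction on size: the pieces have bounded degree but are otherwise arbitrary, and they may all be different. For graphs we obtain a complete answer. We describe the consequences first, and state the main theorem in section 3.

\subsection{Packing graphs}

Graphs $H_1,\dots,H_m$ \emph{pack} into $K_n$ if it contains edge-disjoint copies of them, and they \emph{decompose} $K_n$ if these copies use every edge. Allen, B\"ottcher, Hladk\'y and Piguet \cite{ABHP} proposed the meta-conjecture that sparse graphs pack into a dense graph unless there is a simple obstruction. For bounded degree, Kim, K\"uhn, Osthus and Tyomkyn \cite{KKOT} found a packing whenever a small constant proportion of the edges is left unused. Exact results have required special structure. They include cycles \cite{BHP}, trees \cite{JKKO}, graphs with many leaves \cite{ABCT}, two-factors \cite{GJKKO,KS}, and separable regular graphs among which one two-factor occurs linearly often \cite{GJKKO}.

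Add isolated vertices so that every $H_i$ has $n$ vertices. An \emph{arrangement} is a choice of bijections $V(H_i)\to[n]$. We call it \emph{regular} if the degrees placed on each vertex of $K_n$ add up to $n-1$. Edges are allowed to coincide, so the existence of a regular arrangement depends only on the degree sequences.

\begin{theo}\label{graphs}
For every $\Delta$ there is $K$ such that the following holds for $n\ge K$. Let $H_1,\dots,H_m$ be graphs on $n$ vertices, of maximum degree at most $\Delta$, with $\binom n2$ edges in total. Then they decompose $K_n$ if and only if, for any $K$ of their edges, there is a regular arrangement in which these edges have distinct images.
\end{theo}

The reference to edges cannot be omitted. For $n\equiv5$ mod $8$, take two single edges and let all other graphs be $4$-cycles. There are regular arrangements, but parity forces the two single edges to coincide in all of them. When every $H_i$ is regular the condition is vacuous, so a conjecture from \cite{GJKKO} is a special case of Theorem \ref{graphs}.

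If we do not insist on using every edge, the theorem tells us how much room suffices for all families.

\begin{theo}\label{sharp}
For every $\Delta$ there is $K$ such that, for $n\ge K$, any graphs on at most $n$ vertices, of maximum degree at most $\Delta$, with at most $n(n-\Delta)/2-K$ edges in total, pack into $K_n$.
\end{theo}

This reduces the number of unused edges in \cite{KKOT} from $\eps n^2$ to $(\Delta-1)n/2+O(1)$. It is sharp up to the value of $K$: if $\Delta\mid n$ then a packing of copies of $K_{\Delta+1}$ has all degrees at most $n-\Delta$.

\subsection{Graph designs}

Wilson \cite{W} showed that for fixed $H$ and large $n$, the graph $K_n$ decomposes into copies of $H$ if $|H|$ divides $\binom n2$ and the greatest common divisor of the degrees of $H$ divides $n-1$. These conditions no longer suffice when $H$ grows with $n$. For example, let $4\mid n$ and let $H$ have $n$ vertices, with degrees $2,3,3,4,\dots,4$. A decomposition would have $n/4$ copies, and so only $n/2$ vertices of odd degree to distribute, whereas every vertex of $K_n$ needs one. The correct condition is as follows.

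\begin{theo}\label{designs}
Let $n>n_0(\Delta)$, and let $H$ be a nonempty graph of maximum degree at most $\Delta$ on $n$ vertices, some of which may be isolated. Then $K_n$ decomposes into copies of $H$ if and only if $m=\binom n2/|H|$ is an integer and $m$ copies of the degree sequence of $H$ can be divided into $n$ groups of $m$ numbers, each with sum $n-1$.
\end{theo}

\subsection{Hypergraphs}

Ehard and Joos \cite{EJ} proved that hypergraphs of bounded degree pack into $K^r_n$ if a small proportion of edges is left unused, and they raised several exact problems. Call a pair of vertices \emph{private} if it lies in exactly one edge. Our main theorem extends Theorem \ref{graphs} to $r$-graphs that have $\Omega(n^r)$ private pairs in total. For graphs this hypothesis is automatic. For $r\ge3$ some such hypothesis is needed, since the degrees of pairs give further obstructions, as for Steiner quadruple systems. We do not treat those obstructions here.

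A \emph{tight tree} is an $r$-graph built from one edge by repeatedly adding an edge that consists of a new vertex and $r-1$ vertices of an earlier edge.

\begin{theo}\label{trees}
For all $r\ge3$ and $\Delta$ there is $K$ such that the following holds for $n\ge K$. Consider tight trees on at most $n$ vertices, of maximum degree at most $\Delta$, with $\binom nr$ edges in total. If at least $Kn$ of them have fewer than $n$ vertices, then they decompose $K^r_n$.
\end{theo}

In particular this applies to any such family with $\binom{n-i-1}{r-2}$ trees having $i$ edges for $1\le i\le n-r+1$, which is the hypergraph analogue of the tree packing conjecture (see \cite[section 8]{EJ}).

\subsection{Absorbing with spanning pieces}

The outline of the proof is the absorption scheme of \cite{DP,K3}: we set aside an absorber and a reserve, pack almost everything, push the leftover into the reserve, and absorb what remains. Three things have to be done differently.

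First, rare degrees impose constraints that random choices will not meet, so we place the vertices with rare degrees in advance. This is the only part of the proof that uses the condition on arrangements.

Second, a piece may be an expander, so our only local operation is to permute a few vertices while keeping their neighbours in place. This preserves vertex degrees, and so no edge can be absorbed on its own. We use a network of gadgets that carries degree from one edge to another. The gadgets are related to the transformers of \cite{BKLO} and use the polynomial construction for clique exchanges from \cite{K1,K3}. The network is made of superconcentrators \cite{P}, in the spirit of Montgomery's robust templates \cite{M}.

Third, the absorber must not destroy the quasirandomness of the host. We embed it in thin layers, each by a local rule applied after a random permutation. To such a rule the host looks like a binomial random hypergraph, so all edges are equally likely to be used. Errors are repaired by exchanging vertices, as in Sauer and Spencer \cite{SS}. We argue by compactness, and so obtain no explicit value for $K$.

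\subsection{Organisation}

Section 2 contains definitions and standard tools. In section 3 we state the main theorem and deduce it from five lemmas. These are proved in section 4 (rare degrees), section 5 (packing) and section 6 (absorption). Section 7 derives the theorems above.

\subsection{Notation}

We identify hypergraphs with their edge sets, and add them as multisets. The host has vertex set $V=[n]$, whose elements we call \emph{columns}. We put $N=\binom{n-1}{r-1}$ and write $T+x$ for $T\cup\{x\}$. Degree means vertex degree, and $\deg J$ is the vector of degrees of $J$. An $r$-multigraph is \emph{$\theta$-bounded} if each $(r-1)$-set lies in at most $\theta n$ edges. Two vertices are adjacent if they lie in a common edge; distances refer to this adjacency, and $B(u)$ consists of $u$ and its neighbours. The link of $u$ is the set of $T$ such that $T+u$ is an edge. Congruence modulo $0$ means equality. An event holds \emph{whp} if it has probability $1-n^{-\omega(1)}$. We write $a\ll b$ when $a$ is chosen sufficiently small in terms of $b$. Implied constants may depend on $r$ and on the constant $C$ below, and on $M$ only if we write $O_M$.

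\section{Basic structures}

\subsection{Arrangements}

Let $H_1,\dots,H_m$ be $r$-graphs on $n$ vertices with $\binom nr$ edges in total; we call them \emph{guests}. An \emph{arrangement} is a sequence of bijections $\phi_i:V(H_i)\to V$. It is \emph{regular} if every column has degree $N$ in $\sum_i\phi_i(H_i)$. Two edges \emph{collide} if they have the same image, and a set of edges is \emph{separated} if no two of them collide.

\begin{lemma}\label{zerosum}
Let $0\le g\le\Delta$. A sequence of integers in $[-2\Delta,2\Delta]$ with sum $0$ mod $g$ can be partitioned into subsequences of length at most $4\Delta$, each with sum $0$ mod $g$.
\end{lemma}

\begin{proof}
If $g=0$, order the terms so that all partial sums lie in $(-2\Delta,2\Delta]$. For any $g$, the partial sums now take at most $4\Delta$ values mod $g$. Remove a segment of length at most $4\Delta$ between two equal ones, and repeat.
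\end{proof}

We also use the theorem of B\'ar\'any and Grinberg \cite{BG}: any vectors in the unit ball of a $d$-dimensional normed space can be given signs so that their sum has norm at most $2d$.

\subsection{Typicality and concentration}

Disjoint $r$-graphs $G_1,\dots,G_k$ on $V$ are \emph{typical}, with densities $p_1,\dots,p_k$, if for every fixed $s$, uniformly over distinct $(r-1)$-sets $T_1,\dots,T_s$ and indices $j_1,\dots,j_s$, there are $(\prod_ip_{j_i}+o(1))n$ columns $x$ such that $T_i+x\in G_{j_i}$ for all $i$. Random splitting preserves typicality whp. Exposing columns one at a time and using inclusion-exclusion gives the following.

\begin{lemma}\label{sample}
Let $G_1,\dots,G_k$ be typical, let $A\sub V$ have bounded size and let $P\sub V$ with $|P|\le n/2$. Choose boundedly many distinct columns uniformly from $V\sm(A\cup P)$, and consider the $r$-sets in $A$ and these columns that are not contained in $A$. Up to a total variation error $o(1)+O(|P|/n)$, with a constant depending on the number of columns, each of them independently belongs to $G_j$ with probability $p_j$.
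\end{lemma}

Besides the inequalities of Chernoff and Azuma, we use two standard bounds (see \cite{McD}).

\begin{lemma}\label{conc}
\emph{(i)} Suppose $Y_1,Y_2,\dots\in[0,c]$ are revealed in turn, and their conditional expectations sum to at most $y$. Then $\mb P(\sum Y_i\ge2y)\le e^{-y/3c}$.

\emph{(ii)} Suppose $Y$ is a function of $O(n)$ independent variables, or of a uniformly random permutation of at most $n$ points, and that changing one variable or applying one transposition changes $Y$ by a bounded amount. Then whp $Y=\mb EY+o(n)$.
\end{lemma}

\subsection{Units}

We will embed many guests together, sometimes with vertices in common. Throughout, $\Lambda$ is an integer of polylogarithmic size tending to infinity as specified in section 3.1, and $\ell\ge\log^4n$.

\begin{defn}
A \emph{system} is an $r$-graph $U$ with a family of $n$-sets of vertices, called \emph{sheets}, and an integer \emph{weight} on each vertex. Every vertex is \emph{fixed}, \emph{shared} or \emph{plain}. Fixed vertices are elements of $V$, a plain vertex lies in exactly one sheet, and a shared vertex lies in at least one. Every edge lies in a sheet and has a non-fixed vertex.

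A \emph{placement} is a map $V(U)\to V$ that is bijective on each sheet. It is an \emph{embedding} in $G$ if it maps the edges injectively to edges of $G$.

The \emph{owners} of an edge are its plain vertices if it has any, and its shared vertices otherwise. The edge \emph{belongs} to each sheet containing an owner. Given a placement and a partition of $V$, an edge $f$ \emph{clashes} if the image of some other edge $f'$ meets the same parts as that of $f$, where we disregard $f'$ if it has a plain vertex and $f$ has none.
\end{defn}

\begin{defn}\label{unit}
A \emph{unit}, with parameters $C$ and $\zeta$, is a system $U$ with a set $P\sub V$ and a placement $b$, called the \emph{sketch}, that is the identity on fixed vertices and satisfies the following.
\begin{itemize}
\item[(U1)] There are at most $Cn^{r-1}/\Lambda$ sheets. Each has at most $\zeta n$ non-plain vertices and at least $n/C$ plain vertices of weight zero. Each non-fixed vertex lies in at most $C$ edges and $C$ sheets, and has absolute weight at most $C$.
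\item[(U2)] The multigraph $b(U)$ is $(C/\Lambda)$-bounded. The edges belonging to any one sheet have an image of maximum degree at most $C$. Each column receives total absolute weight at most $C\ell$.
\item[(U3)] For the partition into singletons, $o(n)$ of the edges belonging to each sheet clash. The owners of edges that clash or whose image meets $P$ have total absolute weight $o(\ell n)$.
\end{itemize}
\end{defn}

\begin{lemma}\label{sketch}
Let $U$ satisfy \emph{(U1)} and let $|P|=o(n)$. Suppose $b$ is defined on the non-plain vertices, is injective on each sheet, is the identity on fixed vertices, and satisfies the following.
\begin{itemize}
\item[(a)] For $1\le j<r$, each $j$-set of columns lies in the image of the non-plain part of $O(n^{r-j}/\Lambda)$ edges.
\item[(b)] In each sheet, the edges with a plain vertex have maximum degree $O(1)$. The other edges belonging to the sheet have an image of maximum degree $O(1)$, and $o(n)$ of them clash.
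\item[(c)] The total absolute weight is $O(\ell n)$, and the non-plain vertices put $O(\ell)$ on each column. Absolute weight $o(\ell n)$ is carried by owners of edges that have a non-plain vertex mapped to $P$, or that clash and have no plain vertex.
\end{itemize}
Then $b$ extends to a sketch making $U$ a unit, for a suitable constant $C$.
\end{lemma}

\begin{proof}
Independently for each sheet, map its plain vertices to the unused columns by a random bijection. A sheet contributes $O(1)$ to the degree of an $(r-1)$-set and to the weight at a column, so (U2) holds whp. Given the other sheets, an edge with a plain vertex clashes with probability $O(1/\Lambda)$, and a plain vertex lands in $P$ with probability $o(1)$. Now (U3) follows from Lemma \ref{conc}(ii) and Markov's inequality.
\end{proof}

\section{Main theorem}

\begin{theo}\label{main}
For all $r\ge2$, $\Delta$ and $\eps>0$ there is $K$ such that the following holds for $n\ge K$. Let $H_1,\dots,H_m$ be $r$-graphs on $n$ vertices, of maximum degree at most $\Delta$, with $\binom nr$ edges and at least $\eps n^r$ private pairs in total.
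\begin{itemize}
\item[(i)] They decompose $K^r_n$ if and only if every set of at most $K$ of their edges is separated by some regular arrangement.
\item[(ii)] They decompose $K^r_n$ if there are $Kn$ disjoint pairs of vertices, each pair lying in one guest and having degrees that differ by $1$.
\end{itemize}
\end{theo}

Necessity in (i) is clear. Suppose that sufficiency in (i), or statement (ii), fails for every $K$. This gives a sequence of counterexamples with $n\to\infty$ and $K\to\infty$. We will pass to subsequences freely, and show that the late terms of the sequence do have decompositions. Constants may depend on the sequence.

\subsection{Preparing the guests}

Discard any guests without edges. Let $d_i$ be a most common degree in $H_i$. The \emph{excess} of $v\in V(H_i)$ is its degree minus $d_i$. Vertices of nonzero excess are \emph{tokens}, and the others are \emph{blank}; each guest has at least $n/(\Delta+1)$ blank vertices. An arrangement is regular if and only if every column receives total excess $t:=N-\sum_id_i$. The sum of all excesses is $tn$.

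For $a\ne0$ let $s_a$ count the tokens of excess $a$. We may assume that each $s_a/n$ is bounded or tends to infinity, and in the latter case we call $a$ \emph{plentiful}. Let $g$ be the greatest common divisor of the plentiful values, with $g=0$ if there are none. A token is \emph{rigid} if its excess is not $0$ mod $g$. There are $O(n)$ rigid tokens. Under the hypothesis of (ii) we have $g=1$, so there are none.

Let $\lambda n$ be the number of tokens, and let $a_0$ maximise $s_a$. We may assume that either $\lambda=o(n^{r-1})$ or $\lambda=\Omega(n^{r-1})$, and that one of the following cases always holds.

\smallskip
\emph{Case A:} $\lambda\le\log^{10}n$. Put $\Lambda=\lceil\log^{50}n\rceil$ and $\ell=\log^4n$, and give all vertices weight zero.

\emph{Case B:} $\lambda>\log^{10}n$. Put $\Lambda=\lfloor\log^6n\rfloor$ and $\ell=\lambda/\Lambda$, and let the weight of a vertex be its excess.
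\smallskip

A \emph{pinning} is a map from some of the vertices of the guests to $V$ that is injective on each guest. These vertices are \emph{pinned}, an edge is pinned if all its vertices are, and the \emph{load} of a column is the number of vertices pinned to it.

\begin{lemma}\label{pin}
There is a pinning that separates the pinned edges and has the following properties. In Case A, the pinned vertices are the tokens, all loads are $O(\log^{10}n)$, and each column has total excess $t$. In Case B, the pinned vertices are the rigid tokens, all loads are $O(1)$, and each column has total excess $t$ mod $g$.
\end{lemma}

Fix this pinning. Its loads are at most $\Lambda^{1/4}$.

Next we merge small guests. Partition the guests with fewer than $n/4$ non-isolated vertices into as few classes as possible, so that each class has at most $n/2$ non-isolated vertices and no two vertices pinned to the same column. Replace each class by the disjoint union of its members, padded to $n$ vertices. No excess changes. Any two classes with at most $n/4$ non-isolated vertices share a pinned column, so there are $O(\Lambda^{1/4}\sqrt n)$ such classes. Hence we may assume $m=O(n^{r-1})$.

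There are $\Omega(n^r)$ vertices $u$ in private pairs. Discard those within distance $4$ of a pinned vertex and, if $\lambda=o(n^{r-1})$, those within distance $4$ of a token. The subgraph induced by $B(u)$, rooted at $u$, has boundedly many isomorphism types. So there are $\Omega(n^{r-1})$ guests that each have $\Omega(n)$ such vertices $u$, all of one type and at pairwise distance at least $4$. We call these sets $B(u)$ \emph{sites} and the guests \emph{good}. By Markov's inequality, we may require that every good guest has $O(\lambda n^{2-r})$ tokens.

A \emph{batch} is a set of $O(n^{r-1}/\Lambda)$ guests with $o(n)$ pinned vertices and absolute weight $O(\ell n)$ in total. If a set of guests, each with at most $n/\sqrt\Lambda$ pinned vertices, is split at random into $\Lambda$ parts, then whp all parts are batches. To view guests as a system, we delete the pinned edges, identify each pinned vertex with its column, and take the vertex sets as sheets. Weights are added when vertices are identified. For a batch, $P$ will always be its set of pinned columns.

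Fix a constant $C$ large enough for all the units below, and then constants
\[ \alpha\ll\kappa\ll\tau\ll\mu\ll\rho\ll\delta\ll\zeta\ll1/C. \]

\subsection{Packing, covering and absorbing}

The first two lemmas are proved in section 5, and their constants are arbitrary subject to the stated relations. The other two are proved in section 6.

\begin{lemma}[Packing]\label{pack}
Let $\zeta\ll p_0,1/C$ and $\alpha>0$. Let $G$ be typical with density $p$, and let $U_1,\dots,U_\Lambda$ be units with at most $(p-p_0)\binom nr$ edges in total. Suppose that their sets $P_j$ have size $o(n)$, and that each column lies in $o(\Lambda)$ of them. Let $\sigma_j$ be independent uniformly random permutations of $V$ fixing $P_j$ pointwise. Then whp the $U_j$ have edge-disjoint embeddings in $G$, agreeing with $\sigma_j$ on fixed vertices, such that
\begin{itemize}
\item[(i)] the unused edges form the union of a typical graph and an $\alpha$-bounded graph;
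\item[(ii)] the total weight on each column is within $\alpha\ell\Lambda$ of its average over all columns.
\end{itemize}
\end{lemma}

\begin{lemma}[Covering]\label{cover}
Let $\kappa\ll\rho_0,1/C$, and let $G,R$ be typical with densities at least $\rho_0$. Consider at most $\kappa n^{r-1}$ systems satisfying \emph{(U1)}, each with one sheet, maximum degree at most $C$, no shared vertices, and at most $\kappa n$ fixed vertices, all of absolute weight at most $C$. Suppose that for $1\le j<r$ each $j$-set of columns lies in the fixed part of at most $\kappa n^{r-j}$ edges in total, and that the plain vertices have total absolute weight at most $\kappa\ell\Lambda n$. Then the systems have edge-disjoint embeddings in $G\cup R$ that are the identity on fixed vertices, in which plain vertices put absolute weight at most $\sqrt\kappa\,\ell\Lambda$ on each column.
\end{lemma}

\begin{lemma}[Absorbing]\label{absorb}
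Let $X$ be a $(2\rho/\Lambda)$-bounded $r$-graph on $V$ and let $L_0\sub X$. For any batch of at least $\delta n^{r-1}/2\Lambda$ good guests, there is a unit $U$ with one sheet for each guest and the following property. Whenever $L\sub X$ has $\deg L=\deg L_0$, the guests can be mapped bijectively onto their sheets, respecting the pinning, so that the images of their unpinned edges sum to $U+L$. The weight of a vertex of $U$ is the total weight mapped to it, for every $L$.
\end{lemma}

\begin{lemma}\label{degrees}
There is $c_r>0$ with the following property. Let $G$ be the complement of an $r$-graph of polylogarithmic maximum degree, and let $Z$ be a binomial random subgraph of $G$ with edge probability $q\ge\log^{-200}n$. Then whp every $y\in\mb Z^V$ with $r\mid\sum_xy(x)$ and $\|y-\frac12\deg Z\|_\infty\le c_rqN$ is the degree vector of a subgraph of $Z$.
\end{lemma}

\subsection{Proof modulo lemmas}

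A \emph{switch} of value $a$ consists of a token $u$ of excess $a$ and a blank vertex $u'$ in the same guest. The vertices of all our switches will be at distance at least $4$ from each other and from pinned vertices. For each switch we add to the guest the \emph{virtual} edges $T+u'$ for $T$ in the link of $u$, and $T+u$ for $T$ in the link of $u'$. If the enlarged guest is embedded with $u$ at $x$ and $u'$ at $y$, we may \emph{flip} the switch by exchanging these positions. This moves excess $a$ from $x$ to $y$ and uses no further edges.

Let $\eta>0$ be a small constant. Given guests with at most $\alpha n$ pinned vertices each, and $\omega(n)$ tokens of each of certain values among them, we can make an $\Omega(\eta)$ proportion of the tokens of each of these values into switches, with at most $\eta n$ switches per guest. To do so, select tokens at random, discard those that are too close to each other or to pinned vertices, and choose the blank vertices greedily.

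\step{Step 1: residue guests (Case B only)}
Only $O(1/\alpha)$ guests have more than $\alpha n$ pinned vertices. Make each other guest a \emph{residue guest} with probability $\alpha$. By Chebyshev's inequality we may assume that there are $O(\alpha n^{r-1})$ of them, with $O(\alpha\lambda n)$ tokens in all and $\omega(n)$ tokens of each plentiful value. They contain $\omega(n)$ switches of each such value, with at most $\alpha n$ per guest. For each $x<n$ and each plentiful $a$, fix $\Delta$ switches of value $a$ at the columns $(x,x+1)$, never using a column twice in one guest, and counting pinned columns as used. This can be done greedily, as at each choice only $O(1)$ guests are unavailable and they hold $O(n)$ switches. Discard the remaining switches.

\step{Step 2: guests with many pins}
At most $\Lambda^{3/4}$ of the other guests have more than $n/\sqrt\Lambda$ pinned vertices. Extend the pinning to all their vertices with as few collisions of pinned edges as possible. There are then none. Indeed, the pinned edges have an image of polylogarithmic maximum degree, and each of these guests has at least $n/(\Delta+1)$ newly pinned vertices. So a newly pinned vertex in a collision could be exchanged with another in the same guest whose column is at distance at least $3$ in this image. That removes the collision and creates no other (see Lemma \ref{far}).

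These guests are now finished. Let $G$ consist of the edges of $K^r_n$ that are not images of pinned edges.

\step{Step 3: switch guests (Case B only)}
Among the guests not yet used, call the $\mu n^{r-1}$ with the most tokens of excess $a_0$ \emph{switch guests}. They contain $\Omega(\mu^2\lambda n)$ switches of value $a_0$, with at most $\mu n$ per guest. Split them at random into $\Lambda$ batches, each with $\Omega(\mu^2\ell n)$ switches.

Fix an expander $\Gamma$ on $V$ of bounded degree, in which every set $S$ with $|S|\le n/2$ sends at least $|S|$ edges to its complement. In each batch, fix $\lceil\tau\ell\rceil$ switches on each orientation of each edge of $\Gamma$, and discard the rest. This can again be done greedily, as the unavailable guests hold $O(\tau\ell n)$ switches. By Lemma \ref{sketch} the batches, with their virtual edges, become units.

\step{Step 4: the absorber}
Let $W$ be a random half of $G$ and put $\varrho=(1-e^{-\rho})/2$. Let $\mu'\binom nr$ be the number of real edges in residue guests and switch guests, so $\mu'=O(\mu)$. Choose independent binomial random $r$-graphs $X'_1,\dots,X'_\Lambda$ of density $\rho/\Lambda$, and random subgraphs $L'_j\sub X'_j$ of density $(\varrho-\mu'-\kappa)/\Lambda$.

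Split $\delta n^{r-1}$ unused good guests into $\Lambda$ batches, and apply Lemma \ref{absorb} to the $j$th batch with $X'_j$ and $L'_j$. Embed the resulting units in $G\sm W$ by Lemma \ref{pack}, with permutations $\sigma_j$. Let $A$ be the set of edges used. The unused part of $G\sm W$ consists of a typical graph $G_1$ and an $\alpha$-bounded graph.

Write $X_j=\sigma_j(X'_j)$ and $D_j=\deg\sigma_j(L'_j)$. The $j$th batch can cover its part of $A$ together with any subgraph of $X_j$ that has degree vector $D_j$. The $X_j$ are independent binomial random graphs, independent of $W$. Let $X=W\cap\bigcup_jX_j$, which has density $\varrho+o(1)$. Put each edge of $X$ in $X^0$ with probability $\rho^2$, and split $X^0$ at random into three parts $X^1,X^2,X^3$. Then whp $W\sm X,X^1,X^2,X^3$ are typical.

\step{Step 5: packing and covering}
Embed the switch guests in $X^1$ by Lemma \ref{pack}. Set aside unused good guests with $(\kappa+4\alpha+o(1))\binom nr$ edges in total, and call them \emph{spare}. The guests that have no role so far have
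\[ |G|-|A|-|X|-(4\alpha+o(1))\tbinom nr \]
unpinned edges. Divide them between $G_1$ and $W\sm X$, leaving density at least $\alpha$ unfilled in each. Split them into batches and embed them by Lemmas \ref{sketch} and \ref{pack}. The set $L^*$ of unused edges of $G\sm X$ is now $O(\alpha)$-bounded.

Distribute $L^*$ greedily among the spare guests, so that each receives a matching of size at most $\kappa n$ that avoids its pinned columns. This is possible since each edge has only $O(\alpha n^{r-1}/\kappa)$ unavailable guests. In each spare guest, take one edge from a different site for each edge received, fix its vertices on that edge of $L^*$, and delete it from the guest. Apply Lemma \ref{cover}, with $O(\kappa)$ in place of $\kappa$, to embed the spare guests and the residue guests in $X^2\cup X^3$.

\step{Step 6: correcting the degrees}
Let the absorber temporarily cover the graphs $\sigma_j(L'_j)$, so that we have an arrangement of all guests. In Case A it is regular, since all tokens are at their pinned columns.

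In Case B, let $e(x)$ be the total excess at $x$ minus $t$. These errors sum to zero, and they are divisible by $g$ by Lemma \ref{pin}. By Lemmas \ref{pack}(ii) and \ref{cover} they are $O(\sqrt\kappa\lambda)$. Here we note that the guests of Step 2 contribute $o(\lambda)$, and that the vertices fixed on $L^*$ are blank unless $\lambda=\Omega(n^{r-1})$, when they contribute $O(\alpha\lambda)$.

For $x=1,\dots,n-1$ in turn, flip residue switches at $(x,x+1)$ to make $e(x)$ divisible by $a_0$. Then $e(n)$ is also divisible by $a_0$. The switches of Step 3 lie on $\Lambda$ copies of $\Gamma$, so at least $\tau\lambda\min(|S|,n-|S|)$ of them cross any cut $(S,V\sm S)$ in each direction. As $\kappa\ll\tau$, the max-flow min-cut theorem provides flips that remove all the errors. The arrangement is now regular.

\step{Step 7: absorbing}
Let $L$ be the set of edges of $K^r_n$ that are outside $A$ and are not used by a guest outside the absorber. Then $X\sm X^0\sub L\sub X$, and regularity gives $\deg L=\sum_jD_j$. It remains to partition $L$ into graphs $L_j\sub X_j$ with $\deg L_j=D_j$.

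First assign each $e\in L$ to a uniformly random $j$ with $e\in X_j$. By Chernoff bounds, class $j$ has all degrees $(\varrho\pm O(\rho^3))N/\Lambda$. Let $y_j$ be $D_j$ minus its degree vector. Then $\|y_j\|_\infty=O(\rho^3N/\Lambda)$, the entries of $y_j$ have sum divisible by $r$, and $\sum_jy_j=0$.

We can write $y_j=\sum_{k\ne j}y_{jk}$, where $y_{kj}=-y_{jk}$ is an integer vector with sum divisible by $r$ and entries within $O(\Lambda)$ of those of $(y_j-y_k)/\Lambda$. Indeed, we round these vectors for $1<j<k$ and then solve for each $y_{j1}$.

Let $Z_{jk}$ be the set of edges of $X\sm X^0$ that lie in $X_j$, in $X_k$, and in no other $X_i$. It is a binomial random subgraph of $G$ with edge probability $q=\Theta(\rho^2/\Lambda^2)$, and at each column a proportion $1/2+o(1)$ of it was assigned to $j$. As $\|y_{jk}\|_\infty=O(\rho qN)$, Lemma \ref{degrees} lets us redivide $Z_{jk}$ between $j$ and $k$ so as to add $y_{jk}$ to the degree vector of class $j$. Doing this for all pairs gives the graphs $L_j$. The absorber covers $A\cup L$, which completes the decomposition and proves Theorem \ref{main}. \qed

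\section{Rare degrees}

In this section we prove Lemma \ref{pin}. Given a pinning, call two columns \emph{far} if they are at distance at least $3$ in the image of the pinned edges. If all loads are at most $\lambda_0$, each column is far from all but $O(\lambda_0^2)$ others. A guest is \emph{vacant} at a column if it has no vertex pinned there.

\begin{lemma}\label{far}
Suppose that a pinning is changed into another by moving vertices within a set of pairwise far columns. If two pinned edges collide afterwards, then they collided before, and either neither has changed or they have changed by moves with the same source and the same target.
\end{lemma}

\begin{proof}
An edge contains at most one moved vertex. If this moves from $x$ to $y$, then the new image consists of $y$ and $r-1$ neighbours of $x$. It was not an image before, and it determines $x$, $y$ and the old image.
\end{proof}

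\subsection{Rigid tokens}

Call a pinning \emph{valid} if it pins exactly the rigid tokens and each column has total excess $t$ mod $g$. Any regular arrangement restricts to a valid pinning. We will find a valid pinning with bounded loads and no collisions. This is trivial if there are no rigid tokens, so assume the hypothesis of Theorem \ref{main}(i). In this subsection all tokens are rigid.

Let $\lambda_0-4\Delta$ be a constant bounding twice the average load, and choose constants $K_2\gg K_1\gg\lambda_0$. A \emph{class} consists of the tokens of one guest with one excess. For every set $S$ of values, declare to be \emph{special} the $K_2$ guests having the most tokens with excess in $S$, breaking ties arbitrarily. The \emph{core} consists of the edges of special guests all of whose vertices lie in classes of size less than $K_1$. It has bounded size, so some valid pinning separates it.

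Among such pinnings, take one that minimises the sum of squares of the loads. We claim that all loads are at most $\lambda_0$. Some column $y$ has load at most $\lambda_0-4\Delta$ and carries no vertex of the core. Suppose $x$ has load greater than $\lambda_0$. For each guest take the difference of its pinned excesses at $x$ and $y$, counting a vacancy as $0$. Lemma \ref{zerosum} divides the guests into groups of at most $4\Delta$ whose differences sum to $0$ mod $g$. Some group has more tokens at $x$ than at $y$. Exchanging $x$ and $y$ in these guests keeps the pinning valid and reduces the sum of squares. It keeps the core separated, by the choice of $y$. This proves the claim.

Now take a valid pinning, with loads at most $\lambda_0$ and with the core separated, that has the fewest collisions. Suppose there is a collision. One of its edges lies outside the core, and so has a vertex $u$ that is in a class of size at least $K_1$ or in a guest that is not special. In the first case, exchange $u$ with a member of its class at a far column. By Lemma \ref{far} this removes the collision and creates no other, a contradiction.

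So let $u$ lie in a guest $H$ that is not special. Define sets of values by $S_0=\emptyset$ and the following rule: $S_{j+1}$ consists of $S_j$ and all $a$ such that at least $K_1$ other guests have a token of excess $a$ at a column where $H$ is vacant or has a token with excess in $S_j$. Let $S$ be the set of excesses of tokens that lie in no $S_j$.

We claim that the excess of $u$ is not in $S$. Otherwise $H$ has $k\ge1$ tokens with excess in $S$. All but $2\Delta K_1$ of the other guests have all their tokens with excess in $S$ in the same $k$ columns. These columns hold at most $\lambda_0k$ tokens. So at most $2\Delta K_1+\lambda_0<K_2$ other guests have $k$ or more tokens with excess in $S$, and $H$ would be special.

Let $u_0=u$, and let $y_0$ be its column. Given $u_{j-1}$ at $y_{j-1}$, use the rule to choose a token $w_j$ of the same excess in another guest, at a column $y_j$. Either $H$ is vacant at $y_j$, and we stop, or it has a token $u_j$ there whose excess entered the sets $S_i$ earlier. So we stop within $2\Delta$ steps. There are $K_1$ guests to choose from at each step. We can therefore ensure that the $w_j$ lie in distinct guests, that the guest of $w_j$ is vacant at $y_{j-1}$, and that the $y_j$ are pairwise far.

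For every $j$, move $u_{j-1}$ to $y_j$ and $w_j$ to $y_{j-1}$. The result is a pinning with the same loads and the same total excesses. No two moves have the same source and the same target, so by Lemma \ref{far} we have again removed the collision and created no other. This contradiction proves Lemma \ref{pin} in Case B, and in Case A when $g=0$.

\subsection{The remaining tokens}

Now suppose we are in Case A with $g>0$, so that $\lambda\to\infty$ and $s_{a_0}=\Omega(\lambda n)$. Let $k=4\Delta+4$. Only $O(1)$ guests have more than $n/k^2$ rigid tokens. Pin their other tokens greedily without collisions. We \emph{freeze} all tokens pinned so far; they give loads $O(1)$. The others are \emph{loose}, and have excess divisible by $g$.

Divide $V$ into $k$ blocks, as equally as possible. Let each guest choose a random \emph{empty block}, and assign each of its loose tokens to a random one of the other blocks. The \emph{type} of a loose token consists of its excess and the empty block of its guest. By Chebyshev's inequality, we may assume that for every plentiful $a$ and distinct blocks $I,I'$, the block $I$ is assigned $(1+o(1))s_a/(k(k-1))$ tokens of type $(a,I')$.

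Whp each guest with loose tokens will still be vacant at $n/k^2-o(n)$ or more columns of each block after they are all pinned. So we can greedily pin the loose tokens in their assigned blocks, with no collisions and with loads at most $\lambda_0:=\lceil4k^2\lambda\rceil$. Among all such pinnings take one that minimises $\sum_x\|z(x)\|_2^2$, where the vector $z(x)$ counts the loose tokens of each type at $x$.

Let $x,y$ be far columns in one block, where $y$ has load at most $\lambda_0/2$. We may exchange $x$ and $y$ in any guests that have no frozen token at either, and by Lemma \ref{far} this creates no collision. By the B\'ar\'any--Grinberg theorem we can thereby achieve $\|z(x)-z(y)\|_2=O(1)$, and then the loads remain at most $\lambda_0$. As $z(x)+z(y)$ is unchanged, minimality shows that this bound already holds. Any two columns of a block have a common choice of $y$, so $z(x)$ is within $O(1)$ of its average over the block.

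Thus the total excess at each column differs from $t$ by an error that is $o(\lambda)$ and divisible by $g$, and the errors sum to zero. Furthermore, for each column and each other block $I'$, there are $\omega(1)$ tokens of type $(a,I')$ at that column for every plentiful $a$, and $\Omega(\lambda)$ for $a=a_0$.

To transfer excess $a$ from $x$ to $y$, choose a column $x'$ far from both and in a block containing neither. Move a token of excess $a$ from $x'$ to $y$, which leaves $x'$ far from $x$, and then move one from $x$ to $x'$. In each move use a token not moved before, whose empty block contains the target and whose guest is still vacant there. No collision is created.

First make $O(1)$ transfers from $x$ to $x+1$, for $x=1,\dots,n-1$ in turn, so that all errors become divisible by $a_0$. Then transfer $a_0$ between columns whose errors have opposite signs until all errors vanish. By spreading the choices of $x'$, each column is involved in $O(1)$ transfers of the first kind and $o(\lambda)$ of the second. So suitable tokens are always available, and the loads remain $O(\lambda)$. This completes the proof of Lemma \ref{pin}. \qed

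\section{Packing units}

\subsection{One unit}

\begin{lemma}\label{one}
Let $\beta,\gamma\ll1/M\ll\eta\ll\theta\ll\rho_0,\zeta$ and $\zeta\ll p,1/C$. Let $G,R$ be typical with densities at least $p$ and $\rho_0$. Let $F\sub G$ be $\beta$-bounded and $F'\sub R$ be $\theta$-bounded. Let $U$ be a unit with $|P|\le\gamma n$, and let $\sigma$ be a uniformly random permutation fixing $P$ pointwise.

There is a random procedure that produces a set $Q\sub G$ of \emph{claimed} edges, depending only on $\sigma$ and $G$, and whp also produces a set $Q'$ of \emph{debris} and an embedding $\phi$ of $U$ in $(Q\sm F)\cup((Q'\cap R)\sm F')$. The embedding agrees with $\sigma$ on fixed vertices, and $Q\sm\phi(U)\sub Q'$. The following also hold.
\begin{itemize}
\item[(i)] $Q$ and $Q'$ are $O_M(1/\Lambda)$-bounded, and each column receives absolute weight $O_M(\ell)$. If $e\ne e'$ avoid $P$ then $\mb P(e,e'\in Q)=O_M(\Lambda^{-2})$.
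\item[(ii)] Suppose $|P|=o(n)$. Then there is $\pi$ such that $\mb P(e\in Q)=\pi+o(1/\Lambda)$ for all $e\in G$ avoiding $P$. An $(r-1)$-set avoiding $P$ lies in at most $\sqrt\eta\,n/\Lambda$ edges of $Q'$ in expectation. The expected weight on a column outside $P$ is within $\sqrt\eta\,\ell$ of the average weight per column.
\item[(iii)] Suppose $U$ has one sheet and $P$ is its set of fixed vertices. Then any $j<r$ given plain vertices are mapped to given columns with probability $O_M(n^{-j})$, provided that they lie in a common edge or $j=1$.
\end{itemize}
\end{lemma}

\begin{proof}
We apply a local rule that embeds almost everything, and then repair the errors. Fix a constant $c$ with $\theta\ll c\ll\rho_0,\zeta$. Until we introduce $\sigma$, positions refer to the sketch.

\step{Candidates and cells}
Put each column in a set $Y$ with probability $\zeta$. Call $u$ a \emph{candidate} if $b(u)\in Y$, all vertices within distance $2$ of $u$ are plain, and no other vertex within distance $3$ is at a column of $Y$. The sets $B(u)$ for candidates are disjoint, and no edge meets two of them. Call a vertex \emph{blocked} if it is non-plain or lies in one of these sets. By (U1), (U2) and Lemma \ref{conc}(ii), we can fix $Y$ so that each sheet has $O(\zeta n)$ blocked vertices, and so that for any $C$ or fewer sheets, at least $\zeta n/2$ columns carry a candidate in each of them.

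Partition $V\sm P$ at random into \emph{cells} of size $M$ or $M+1$, and let the elements of $P$ be singleton cells. An edge is \emph{live} if its image avoids $P$, meets $r$ cells, and does not clash for this partition. Distinct live edges meet distinct sets of cells. A cell is \emph{crowded} for a sheet if it carries more than $\sqrt\zeta M$ blocked vertices of the sheet, or fewer than $M/2C$ unblocked vertices of weight zero. Let $D_0$ consist of the owners of edges that are not live, and the non-fixed vertices whose cell is crowded for one of their sheets.

A non-fixed vertex outside $P$ has a crowded cell with probability at most $\eta$. By (U2), the image of an edge differs in exactly $j\ge1$ columns from $O(n^j/\Lambda)$ other images. So an edge that avoids $P$ and does not clash for singletons is live with probability $1-o(1)$. A transposition of columns affects $O_M(1)$ vertices of a sheet. By (U3), Lemma \ref{conc}(ii) and Markov's inequality, we can fix the cells so that $D_0$ has $O(\eta n)$ vertices in each sheet and absolute weight $O(\eta\ell n)$.

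Discard the candidates $u$ for which $B(u)$ meets $D_0$. Any $C$ or fewer sheets still have $\zeta n/3$ columns that carry a candidate in each.

\step{The local rule}
To \emph{move} a non-fixed vertex $v$ to a column $z$ is to exchange its position with that of the vertex at $z$, in every sheet containing $v$. We only do this when the displaced vertices are plain, so the result is a placement.

Let $G^\sigma=\sigma^{-1}(G)$ and start from $b$. Freeze the fixed vertices and the vertices in $P$. For each candidate $u$, freeze $B(u)$ if all edges inside it are mapped to $G^\sigma$. Then treat the other vertices in turn: first the shared ones, then the plain ones of nonzero weight, then the rest.

The \emph{options} for $v$ are its current column, and the columns of its cell whose occupants in all sheets of $v$ are plain, unfrozen and untreated. Move $v$ to the first option that maps to $G^\sigma$ every live edge at $v$ whose other vertices are all frozen or treated. If there is none, then $v$ stays where it is and \emph{fails}.

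To specify the order, join two non-fixed vertices if they share an edge, or share a sheet and a cell. This graph has degree $O_M(1)$. Colour it with $O_M(1)$ colours so that vertices within distance $2$ have different colours, and within each of the three stages go through the colours in order. Then the final position of a vertex, and whether it fails, are fixed functions of the restriction of $G^\sigma$ to a fixed set of $O_M(1)$ columns outside $P$. By Lemma \ref{sample}, in estimating such events we may treat $G^\sigma$ as binomial, with error $o(1)+O_M(|P|/n)$. This remains true if we condition on the values of $\sigma$ at $r$ or fewer columns, except that in the case of $r$ columns the status of that one $r$-set is determined.

Let $\psi$ be the resulting placement composed with $\sigma$. Let $Q$ be the set of images under $\psi$ of live edges that lie in $G$.

A \emph{possible image} of a live edge is an $r$-set with one column from each of its cells. Let $D$ consist of $D_0$, the vertices that fail, and the owners of live edges having a possible image in $\sigma^{-1}(F)$. Then $\psi$ maps the edges that avoid $D$ injectively to $Q\sm F$.

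\step{There are few errors}
Let $k=\lceil\eta M\rceil$. Call a cell \emph{unsafe} for a sheet if we can choose $k$ plain vertices of the sheet in the cell, $k$ columns of the cell, and for each chosen vertex some positions of its neighbours within their cells, so that no chosen vertex has all its live edges in $G^\sigma$ when put at any chosen column. Different pairs of a vertex and a column involve different $r$-sets. So in the binomial model this has probability at most
\[ 4^{M+1}(M+1)^{Crk}(1-p^C)^{k^2}<\eta. \]
At most $2k$ plain vertices of the sheet fail in a safe cell, because the final columns of the last $k$ to be treated were options for all the earlier ones.

Call a shared vertex \emph{unsafe} if, for some positions of its neighbours within their cells, fewer than $p^CM/2$ columns of its cell map all its live edges without plain vertices to $G^\sigma$. This has probability less than $\eta$. A safe shared vertex outside $D_0$ does not fail, as all but $C\sqrt\zeta M$ columns of its cell are options.

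A given vertex is put in $D$ on account of $F$ with probability $O_M(\beta)$. By (U2), each column affects only $O_M(1)$ of these three kinds of event for any one sheet. So Lemma \ref{conc}(ii) shows that whp
\begin{equation}\label{few}
\text{each sheet has $O(\eta n)$ vertices in $D$.}
\end{equation}

A plain vertex $v\notin D_0$ of nonzero weight has at least $M/2C$ options when it is treated. The $r$-sets that decide them are distinct, and have not been examined before, except possibly for the option $b(v)$. So $v$ fails with probability at most $(1-p^C)^{M/2C-1}<\eta$ in the binomial model. Writing $w$ for weight, we deduce
\begin{equation}\label{weight}
\textstyle\sum_v|w(v)|\,\mb P(v\in D)=O(\eta\ell n).
\end{equation}

\step{Partners}
Consider at most $C$ sheets, a column $y$, and a set $\mathcal T$ of at most $C$ sets of $r-1$ columns. We claim that whp, for all such choices, at least $2cn$ columns $z$ have the following properties under $\psi$:
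\begin{itemize}
\item in each of the sheets, the vertex at $z$ is a frozen candidate $u$, and $\psi(T)+y\in R\sm F'$ for every $T$ in the link of $u$;
\item $T+z\in R\sm F'$ for every $T\in\mathcal T$.
\end{itemize}
Indeed, the sketch has $\zeta n/3$ columns that carry candidates in all these sheets. For each of them, the requirements concern only the images under $\sigma$ of $O(1)$ columns. By Lemma \ref{sample} they hold with probability at least $(p\rho_0)^{O(1)}-O(\theta)$. Each column is relevant to $O(1)$ candidates in these sheets, so the claim follows from Lemma \ref{conc}(ii).

\step{Repair}
Split $D$ into $O(1)$ independent sets, and go through them in order, starting from $\psi$. Suppose we have reached $v\in D$, at column $y$. Apply the claim to the sheets of $v$, with $\mathcal T$ the set of current images of the members of its link. Move $v$ to a uniformly random $z$ as in the claim, subject to the three conditions below. The displaced candidates are the \emph{partners} of $v$, and the new images of edges at $v$ and at its partners are \emph{created} in this step.
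\begin{itemize}
\item[(a)] No partner $u$ has been used before, or has a vertex of $D$ in $B(u)$.
\item[(b)] No created $r$-set was created in an earlier step.
\item[(c)] The column $z$ is not in the current image of an edge that shares a non-fixed vertex with an edge at $v$.
\end{itemize}

We show that whp there are always at least $cn$ choices. By \eqref{few}, condition (a) excludes $O(\eta n)$, and (c) excludes $O(1)$. For (b), suppose there have been at least $cn$ choices so far, and that the image of $U$ is $O_M(1/\Lambda)$-bounded at the start of the current independent set. The links of the vertices in this set do not change while we go through it.

Fix an $r$-set $e$. It can be created as $T+z$ in only $O_M(n/\Lambda)$ steps for this set. It can be created as $\psi(T)+y$ for only $O(n/\Lambda)$ candidates, by (U2), and for each of them in at most one step. So the conditional probabilities of creating $e$ sum to $O_M(1/\Lambda)$. By Lemma \ref{conc}(i), any given family of $O(n)$ $r$-sets whp has $O_M(n/\Lambda)$ created members.

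We apply this to the family of $r$-sets containing a given $(r-1)$-set, and to the family of all $\psi(T)+y$ with $y$ given and $T$ in the link of a candidate in a given sheet. It follows that the image of $U$ stays $O_M(1/\Lambda)$-bounded, and that (b) excludes $o(n)$ choices.

Let $\phi$ be the final placement. An edge that meets $D$ or a partner is mapped to $R\sm F'$, and the other edges keep their images in $Q\sm F$. Let $Q'$ consist of all images ever taken, from $\psi$ onwards, by edges that meet $D$ or a partner.

We check that $\phi$ is injective on edges. Suppose $f\ne f'$ have the same final image. By (b), they last changed in the same step, moving $v$ say. The edges at the partners of $v$ are live and their new images avoid $z$, so these images are distinct from each other and from those of the edges at $v$. Hence $v\in f\cap f'$. Moving a vertex of $f\cap f'$ does not affect whether the two images are equal, whereas by (c) moving a vertex that lies in just one of $f,f'$ makes them unequal. So $\psi(f)=\psi(f')$, and no vertex of $D$ lies in just one of $f,f'$.

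If $f$, say, has a plain vertex $u$, then $f$ clashes and $u\in D_0$. Also $u\notin f'$, as otherwise both edges lie in one sheet. If neither has a plain vertex, then both clash and they differ in a shared vertex, which lies in $D_0$. Either way we have a contradiction.

\step{Estimates}
Each live edge has $O_M(1)$ possible images, so $Q$ is $O_M(1/\Lambda)$-bounded. There are $O_M(n^{2r-j}/\Lambda^2)$ pairs of possible images that meet in $j$ columns, and $\sigma$ maps such a pair to $(e,e')$ with probability $O(n^{j-2r})$. The absolute weight on a column is $O_M(\ell)$ under $\psi$, and Lemma \ref{conc}(i) shows that whp the repair adds $O(\ell/c)$. This gives (i).

Now let $|P|=o(n)$. We have
\[ \mb P(e\in Q)=\sum_{f,\,e'}\mb P(\sigma(e')=e)\;\mb P(\psi(f)=e\mid\sigma(e')=e), \]
where $f$ is live and $e'$ is a possible image of $f$. Up to $o(1)$, the conditional probability can be computed in the binomial model, and so does not depend on $e\in G$. This gives the first part of (ii).

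Similarly, $\mb P(\psi(v)=x)=(1+o(1))/n$ when $b(v),x\notin P$. Also, if $j<r$ then for any $v$, any $v_1,\dots,v_j$, and distinct $x_1,\dots,x_j\notin P$,
\begin{equation}\label{joint}
\mb P\big(v\in D\text{ and }\psi(v_i)=x_i\text{ for all }i\big)\le(\mb P(v\in D)+\eta)\,n^{-j}.
\end{equation}
To see this, sum over the positions of the $v_i$ in their cells, and condition on the $j$ relevant values of $\sigma$. The conditioning determines no $r$-set, and the part of the event due to $F$ still has probability $O_M(\beta)$.

Consider the debris through an $(r-1)$-set $S$ avoiding $P$. Suppose it comes from an edge containing $v\in D$. Each vertex sent to $S$ is at its position under $\psi$, or has been moved to a prescribed column, which has conditional probability at most $1/cn$. Suppose instead it comes from an edge $f$ at a partner $u$ of $v$. There are $O(n)$ choices of $(u,f)$, each with conditional probability at most $1/cn$, and the image is $\psi(f)$ or $\psi((f\sm\{u\})+v)$. Summing \eqref{joint} over $v$ and using \eqref{few}, the expected number of debris edges through $S$ is $O(c^{-r}\eta n/\Lambda)$.

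Under $\psi$, the expected weight on $x\notin P$ is within $o(\ell)$ of the average. By \eqref{weight} and \eqref{joint}, the vertices of $D$ that leave or arrive at $x$ change it by $O(\eta\ell/c)$ in expectation. By \eqref{few} and \eqref{joint}, a given candidate leaves $x$, or arrives there, with probability $O(\eta/cn)$, so the partners also contribute $O(\eta\ell/c)$. This proves (ii).

Finally, (iii) follows from the same case analysis, using only that any $j$ plain vertices take given positions under $\psi$ with probability $O_M(n^{-j})$.
\end{proof}

\subsection{Many units}

\begin{proof}[Proof of Lemma \ref{pack}]
Let $\rho_0=\min(\alpha,p_0)/4$. Reserve a random $R\sub G$ of density $\rho_0$ and put $G_0=G\sm R$. Choose constants as in Lemma \ref{one}, with $p_0/2$ in place of $p$. Divide the units into a bounded number of rounds, each containing so few units that, by Lemma \ref{one}(i), the edges claimed in a round form a $\beta$-bounded graph.

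In round $i$, apply Lemma \ref{one} to each unit in turn with the pair $G_i,R$. Let $F$ be the set of edges claimed earlier in this round, and $F'$ the set of all earlier debris in $R$. Obtain $G_{i+1}$ from $G_i$ by deleting all edges claimed in the round.

We show that whp $G_{i+1},R$ are typical if $G_i,R$ are. The sets $Q_j$ claimed in the round are independent. Any $k$ given edges of $G_i$ avoid $P_j$ for all but $o(\Lambda)$ values of $j$, and then meet $Q_j$ with probability $k\pi_j+o(1/\Lambda)$. So they all survive with probability $\exp(-k\sum_j\pi_j)+o(1)$. Each $Q_j$ affects a count in the definition of typicality by $O_M(n/\Lambda)$, so Azuma's inequality gives the claim.

Since $\pi_j|G_i|\le|U_j|+o(n^r/\Lambda)$, the densities of the $G_i$ stay above $p_0/2$. Each $(r-1)$-set meets $o(\Lambda)$ of the sets $P_j$, so by Lemmas \ref{one} and \ref{conc}(i), whp all the debris together is $3\sqrt\eta$-bounded. In particular $F'$ is always $\theta$-bounded. An unused edge lies in the last $G_i$, in $R$, or in the debris, which gives (i). Part (ii) follows from Lemma \ref{one} and Azuma's inequality.
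\end{proof}

\begin{proof}[Proof of Lemma \ref{cover}]
Choose constants as in Lemma \ref{one}, with $\kappa\ll\beta,\gamma$. Each system is a unit, with any sketch and with $P$ its set of fixed vertices. Embed them in turn, letting $F$ and $F'$ be the edges of $G$ and $R$ used so far.

Fix an $(r-1)$-set $S$. By Lemma \ref{one}(iii), an edge whose fixed part meets $S$ in $j$ columns has an image containing $S$ with conditional probability $O_M(n^{j-r+1})$. These probabilities sum to $O_M(\kappa n)$ over all systems, and each system contributes at most $C$ edges through $S$. By Lemma \ref{conc}(i), whp the used edges stay $O_M(\kappa)$-bounded, so the process can be completed. The same argument bounds the weight on each column by $O_M(\kappa\ell\Lambda)$.
\end{proof}

\section{Absorption}

\subsection{Gadgets}

All sites are copies of one rooted $r$-graph. Label its vertices other than the root by $[h]$. Let $F$ be the link of the root, and let $I$ be the set of edges inside $[h]$. As the root is in a private pair, some label $w$ lies in exactly one member of $F$.

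A \emph{frame} is an injection $S$ defined on $[h]$. For a vertex $x$ outside it, let $x*S=\{S(T)+x:T\in F\}$. A \emph{crossbar} consists of disjoint frames $S_1,\dots,S_k$ and further distinct vertices $x_1,\dots,x_k$, its \emph{centres}. For any permutation $\pi$ of $[k]$ it can \emph{cover} $\sum_i(x_{\pi(i)}*S_i+S_i(I))$. Thus a crossbar can be installed on $k$ sites of a guest, and changing $\pi$ only permutes the images of their roots.

A \emph{gadget} is a family of crossbars. A \emph{state} is a choice of permutation for each, and covers the sum of what they cover. Let $J_1,\dots,J_k$ be $r$-graphs on a set $V_0$, and call all other vertices \emph{new}. A gadget \emph{realises} $J_1,\dots,J_k$ if there is a simple $r$-graph $A$ such that:
\begin{itemize}
\item every edge of $A$ has a new vertex, and for each $i$ some state covers exactly $A+J_i$;
\item every frame and every edge of $A$ meets $V_0$ in a subset of an edge of some $J_i$.
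\end{itemize}

\begin{lemma}\label{gadget}
Any $r$-graphs $J_1,\dots,J_k$ with the same degree vector are realised by a gadget, whose size is bounded in terms of $k$, $|J_1|$, $r$ and $\Delta$.
\end{lemma}

\begin{proof}
We repeatedly use the following remark. Suppose that pairs $(J^s_1,J^s_2)$ are realised by gadgets with disjoint sets of new vertices, and that $\sum_sJ^s_i=J_i+E$ for $i=1,2$. Suppose also that $E$ is simple, and that each of its edges has a vertex outside $V_0$ and meets $V_0$ within an edge of $J_1\cup J_2$. Then the union of these gadgets realises $J_1,J_2$.

The \emph{exchange} $(x,y;T_0,T_1)$ is the pair $\{T_0+x,T_1+y\}$, $\{T_0+y,T_1+x\}$, where $T_0\ne T_1$, and $x\ne y$ lie outside $T_0\cup T_1$.

\step{Exchanges with $|T_0\cap T_1|=r-2$}
Take frames $S_0,S_1$ that differ only at the label $w$, such that $S_i$ maps the member of $F$ containing $w$ to $T_i$, and all their other vertices are new. Fix a prime $p\ge4h$. For $i=0,1$ take a copy of $[h]\times\mb F_p$ in which $(a,0)$ is identified with $S_i(a)$ and the other vertices are new. A polynomial $f$ over $\mb F_p$ defines a frame $a\mapsto(a,f(a))$ in it.

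Let $\Upsilon_i$ consist of the frames with $\deg f<r-1$, which include $S_i$. Let $\Upsilon'_i$ consist of those with $f$ monic of degree $r-1$. By interpolation, the copies of $F$ in either family decompose the blowup of $F$. Put
\[ \mathcal S_0=\Upsilon'_0\cup(\Upsilon_1\sm\{S_1\}),\qquad\mathcal S_1=(\Upsilon_0\sm\{S_0\})\cup\Upsilon'_1. \]
The copies of $F$ in $\mathcal S_i$ then sum to $E_0+\{T_i\}$, for a simple $(r-1)$-graph $E_0$ that does not depend on $i$ and has a new vertex in each edge. Frames given by different polynomials share at most $r-1$ vertices. So the copies of $I$ in $\mathcal S_0\cup\mathcal S_1$ are edge-disjoint, and each of their edges has a new vertex.

Each frame meets at most $2hp^{r-2}$ of the $2p^{r-1}-1$ frames in the other family. By Hall's theorem we can match $\mathcal S_0$ to $\mathcal S_1$ in disjoint pairs. Make each pair a crossbar with centres $x,y$. Giving $\mathcal S_0$ to $x$ and $\mathcal S_1$ to $y$, or the reverse, realises the exchange.

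\step{General exchanges}
Pass from $T_0$ to a set of new vertices, then to a second set of new vertices, and then to $T_1$, changing one vertex at a time. Apply the remark to the exchanges between consecutive sets.

\step{Two disjoint graphs}
Let $J_1\cap J_2=\emptyset$. Match the vertex-edge incidences of $J_1$ to those of $J_2$, preserving vertices. This gives a set $\mathcal I$ of incidences, two partitions $\Pi_1,\Pi_2$ of $\mathcal I$ into $r$-sets with no common part, and a map $f:\mathcal I\to V_0$ with $f(\Pi_i)=J_i$. Regard the elements of $\mathcal I$ as new vertices.

Change $f$ to the identity one element at a time. Each change alters one edge of $f(\Pi_1)$ and one of $f(\Pi_2)$, and together these form an exchange. All the edges that arise are distinct, because $J_1\cap J_2=\emptyset$.

Next turn $\Pi_1$ into $\Pi_2$ by exchanges, as follows. Choose a part $e$ of $\Pi_2$ that is not yet present, and a current part with the largest intersection with $e$. Swap the missing elements of $e$ into this part one at a time. A part that is removed never recurs. Indeed, it has an element of $e$ which from then on lies in a part having a larger intersection with $e$.

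The remark applies to all these exchanges, with $E$ consisting of $\Pi_1$, $\Pi_2$ and the intermediate edges.

\step{The general case}
For each $x\in e\in J_1$ take a crossbar with $k+1$ frames, whose centres are $x$ and $k$ new vertices, and whose frames are new. For $0\le i\le k$, let $M_i$ be the set of edges at centres that are covered when every crossbar uses the cyclic shift by $i$. The $M_i$ are disjoint and have the same degree vector.

For each $x\in e\in J_1$, delete from $M_0$ one edge $T_{e,x}+x$ of the corresponding crossbar. For each $e$, add $r-1$ disjoint edges that each take one vertex from every $T_{e,x}$. Call the result $E_1$. For $1\le i\le k$, the graph $J_i+E_1$ is disjoint from $M_i$ and has the same degree vector, so we can add a gadget realising this pair.

To cover $J_i$, put the crossbars in shift $i$, let the $i$th gadget cover $J_i+E_1$, and let the $j$th cover $M_j$ for $j\ne i$. The edges covered besides $J_i$ do not depend on $i$, and they have the required properties.
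\end{proof}

\subsection{The network}

Let $X$ and $L_0$ be as in Lemma \ref{absorb}, and put $\xi=\rho/\Lambda$. Let $q=\lceil n^{1/3}\rceil$ and $\Omega=[q]^3$. Fix a surjection $\nu:\Omega\to V$ with fibres of size at most $2$, and a map $\iota:V\to\Omega$ such that $\nu\iota$ is the identity. The Hamming graph on $[q]^d$ joins points that differ in one coordinate. We orient its edges arbitrarily and call them \emph{arcs}; a reversed arc counts negatively. A \emph{square} is a $4$-cycle using two coordinates.

\begin{lemma}\label{fill}
An integer circulation on the Hamming graph on $[q]^d$, with entries of absolute value at most $qk$, where $k\in\mb N$, is an integer combination of triangles and squares with coefficients of absolute value at most $3k$.
\end{lemma}

\begin{proof}
We use induction on $d$, the case $d=0$ being trivial. By total unimodularity \cite{BT}, the circulation is a sum of integer circulations $f_1,\dots,f_q$ with entries of absolute value at most $k$. Let $p_j$ be the map that sets the last coordinate to $j$. An arc $e$, its projection $p_j(e)$, and the arcs joining the ends of $e$ to their projections form a triangle, a square or the zero cycle. Summing these with coefficients $f_j(e)$ gives $f_j-p_j(f_j)$. A given triangle or square arises from at most three pairs $(e,j)$, and does not lie within a slice $p_j([q]^d)$. Finally, $p_j(f_j)$ is a circulation on the $j$th slice with entries at most $qk$ in absolute value, so induction applies to it.
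\end{proof}

A \emph{type} is an arc $aa'$ of $\Omega$, or a symbol $[a]$ with $a\in\Omega$. Define $\partial(aa')=a'-a$ and $\partial[a]=ra$ in $\mb Z^\Omega$, and extend linearly.

A \emph{wire} of type $z$ is a pair of disjoint $r$-graphs $W^0,W^1$ with $\deg W^1-\deg W^0=\nu(\partial z)$, built from new vertices of its own as follows. For an arc $aa'$, take $W^0=\{T+\nu(a)\}$ and $W^1=\{T+\nu(a')\}$, where $T$ is new; if $\nu(a)=\nu(a')$, take both empty. For $[a]$, take disjoint new sets $T_1,\dots,T_r$. Let $W^1$ consist of the edges $T_i+\nu(a)$, and $W^0$ of $r-1$ disjoint transversals of the $T_i$.

Each wire will run between two \emph{gates}, its tail and its head. When it is \emph{off}, its tail covers $W^0$ and its head covers $W^1$. When it is \emph{on}, these are reversed. Either way, each of its edges is covered once.

\step{Source gates}
A source gate has an integer combination $v$ of types. For each type $z$, it is the tail of $v(z)$ wires of that type if $v(z)>0$, and the head of $-v(z)$ wires if $v(z)<0$. We \emph{activate} it by turning all its wires on. There are three kinds.

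For each $e\in X$, choose a random $a_e\in\Omega$. Let $u_e$ be the sum of $[a_e]$ and, for each $x\in e$, the path from $a_e$ to $\iota(x)$ that corrects the three coordinates in order. Then $\partial u_e=\sum_{x\in e}\iota(x)$. If $e\in L_0$, we make a gate with $v=u_e$ that covers $e$ unless it is activated. If $e\notin L_0$, we make a gate with $v=-u_e$ that covers $e$ only when it is activated.

The expected number of paths through an arc is $O(1/q)$ times the maximum degree of $X$. So we can fix the $a_e$ such that each arc is used $O(\xi n^{r-1}/q)$ times and each $[a]$ is used $O(\xi n^{r-1})$ times.

For each arc $aa'$ and each sign, we make $O(\xi n^{r-1}/q)$ gates with $v=\pm([a']-[a]-r\cdot aa')$. For each triangle or square and each sign, we make $O(\xi n^{r-1}/q^2)$ gates with $v$ equal to that cycle. In both cases the implied constants are large enough for the use below, and we note that $\xi n^{r-1}/q^2\to\infty$.

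For every source gate, activation leaves the degree vector of the edges it covers unchanged.

\step{Routing gates}
Pippenger \cite{P} showed that for every $k$ there is an acyclic digraph of bounded degree, with $O(k)$ vertices including $k$ inputs and $k$ outputs, in which any set of inputs is joined to any equally large set of outputs by vertex-disjoint paths.

For each type $z$ take such a digraph, with $k$ the number of wires of type $z$ at source gates. Make its vertices gates and its edges wires of type $z$. Attach the wires whose tail is a source gate to distinct inputs, and those whose head is a source gate to distinct outputs. If one of these new gates has equally many incoming and outgoing wires on, then the edges it covers have the same degree vector as when all wires are off.

\step{Using the network}
Let $L\sub X$ with $\deg L=\deg L_0$. Activate the gates of the edges in $L\triangle L_0$. Their vectors $v$ sum to $\sum_ac(a)[a]+f$, where $f$ is a combination of arcs and $rc+\partial f=0$. In particular $\sum_ac(a)=0$, and we have $\|c\|_\infty=O(\xi n^{r-1})$.

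The Hamming graph has Laplacian spectral gap $q$, so any set $S$ of at most half its vertices has at least $q|S|/2$ boundary edges. By max-flow min-cut, $c$ is the boundary of an integer flow with entries $O(\xi n^{r-1}/q)$. Activating gates of the second kind along this flow cancels $c$, and leaves a circulation with entries $O(\xi n^{r-1}/q)$. By Lemma \ref{fill}, we can cancel this by activating gates of the third kind.

Now each digraph has equally many active inputs and outputs, and we turn on the wires along disjoint paths joining them. Every gate covers a graph with its original degree vector. Together the gates cover each edge of each wire once, and they cover exactly $L$ within $X$.

\subsection{Installing the network}

\begin{proof}[Proof of Lemma \ref{absorb}]
For each gate, list all graphs on its wires, and on its edge of $X$ if it has one, that it may be required to cover. There are $O(1)$ of these and they have the same degree vector. Realise them by a gadget from Lemma \ref{gadget}, using new vertices of its own. We regard the columns as fixed vertices, and the new vertices of wires and gadgets as shared. The \emph{network edges} are the edges of wires and of the graphs $A$ of the gadgets. They are distinct, and for every admissible $L$ some state covers each of them once, together with $L$.

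There are $O(\xi n^r)$ gadgets. Each column lies in $O(\xi n^{r-1})$ of them, since it is involved in $O(q)$ types of arc and each arc lies in $O(q)$ triangles and squares. A frame or network edge has two or more fixed vertices only if these all lie in the edge of $X$ belonging to its gate. So for $j<r$, each $j$-set of columns lies in $O(\xi n^{r-j})$ frames and network edges.

Colour the shared vertices with $O(1)$ colours so that no gadget repeats a colour, and divide $V$ equally among the colours. Map each shared vertex independently to a random column of its colour that is not a fixed vertex of its gadgets. This map $b$ is injective on each gadget. Each gadget shares non-fixed vertices with $O(1)$ others, so Chernoff bounds show that whp each $j$-set, for $j<r$, lies in $O(\xi n^{r-j})$ images of frames and network edges.

Call a gadget \emph{dirty} if one of its shared vertices lies in a network edge that collides with another network edge. Each gadget is dirty with probability $O(\xi)$. So we can fix $b$ with the bounds above and with $O(\xi^2n^r)$ dirty gadgets. The \emph{footprint} of a gadget is the image of its vertices and those of the gadgets sharing a wire with it.

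Divide the batch into $\Omega(\delta n^{r-1}/\Lambda)$ teams, each having as many guests as the largest number of crossbars in a gadget. Assign the gadgets greedily to teams so that:
\begin{itemize}
\item the footprints in a team are disjoint from each other and from the team's pinned columns;
\item each team has at most $c\zeta n$ gadgets, for a small constant $c$, and at most $\sqrt\xi\,n$ dirty ones.
\end{itemize}
For any gadget these conditions exclude $O(\xi n^{r-1}/\zeta)+o(n^{r-1}/\Lambda)$ teams, which is fewer than all as $\rho\ll\delta,\zeta$.

Install the crossbars of each gadget in different guests of its team, on unused sites. Let $U$ consist of the network edges, and the unpinned edges of the guests that do not lie inside a used site. The vertices that are neither pinned nor in a used site are plain. As no edge meets two sites, and no edge meets both a site and a pinned vertex, every edge of $U$ of the second kind either has a plain vertex or is pinned; so it has a plain vertex. Every state of the network maps the guests bijectively onto their sheets, and a suitable state covers $U+L$. The weights do not depend on the state, because all roots in a guest have the same degree.

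Condition (U1), and conditions (a) and (b) of Lemma \ref{sketch}, hold by construction. For (c), suppose first that $\lambda=o(n^{r-1})$. Then no token is in or adjacent to a site, so only the $o(n)$ pinned vertices and their neighbours matter. Otherwise $\ell=\Omega(n^{r-1}/\Lambda)$, and (c) follows since each sheet has only $o(n)$ of the relevant edges. So Lemma \ref{sketch} completes the proof.
\end{proof}

\subsection{Prescribed degrees}

\begin{proof}[Proof of Lemma \ref{degrees}]
Whp $Z$ is $2q$-bounded, has degrees $(1+o(1))qN$, and the links of any two columns have at least $q^2N/2$ common members.

Give all edges the same weight $1/2+O(c_r)$, chosen so that the weighted degrees have the same sum as $y$. Let $z$ be $y$ minus the weighted degree vector, so $\|z\|_\infty=O(c_rqN)$. For each pair $\{x,x'\}$, shift total weight $(z(x)-z(x'))/n$ from the edges $T+x'$ to the edges $T+x$, evenly over the common members $T$ of their links. The weighted degree vector is now $y$. Each edge has changed by $O(c_r)$, so all weights lie in $[1/4,3/4]$.

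Keep each edge independently with probability equal to its weight. We obtain $Z'\sub Z$ whose degrees are within $E:=\sqrt N\log n$ of $y$, such that for all $x\ne x'$ at least $q^2N/40$ sets $T$ have $T+x\in Z'$ and $T+x'\in Z\sm Z'$.

Add or delete edges until $Z'$ has $\sum_xy(x)/r$ edges. Then, while some $x$ has too large a degree and some $x'$ too small a degree, replace an edge $T+x$ of $Z'$ by $T+x'$. This takes $O(nE)$ operations. Call a column \emph{busy} once it has been in $n^{1/4}E$ altered edges, and always choose the added or deleted edge, or the set $T$, to avoid busy columns. There are $O(n^{3/4})$ busy columns, and every column lies in $O(n^{1/4}E)$ altered edges. So only $o(q^2N)$ choices are ever excluded, and the process can be completed.
\end{proof}

\section{Applications}

Theorem \ref{graphs} is the case $r=2$ of Theorem \ref{main}(i), since every edge of a graph is a private pair. In the proofs below, $K$ is the constant from that theorem, and we call the edges to be separated, and their vertices, \emph{selected}.

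\begin{proof}[Proof of Theorem \ref{sharp}]
Let the guests have at most $n(n-\Delta)/2-K'$ edges, where $K'\gg K,\Delta$. Add single edges as further guests to bring the total to $\binom n2$, and select any $K$ edges. Arrange the original guests so that their selected edges are separated, and subject to this, minimise $\sum_xd(x)^2$, where $d(x)$ is the total degree at $x$. Call a column \emph{free} if it carries no selected vertex.

If $y$ is free then $|d(x)-d(y)|\le\Delta$ for all $x$. Otherwise, exchanging $x$ and $y$ in a suitable guest would reduce the sum of squares, and would keep the selected edges separated. If some $d(x)\ge n$, it follows that $\sum_xd(x)\ge n(n-\Delta)-2K\Delta$, which is false.

So the deficits $n-1-d(x)$ are nonnegative and differ by at most $2\Delta$. Their sum is twice the number of added edges, and so is at least $2K'$. Place the selected single edges on disjoint pairs of free columns with positive deficit. The remaining deficits have even sum, and none exceeds half of it. They are therefore the degrees of a loopless multigraph, on which we place the other single edges. Theorem \ref{graphs} now applies.
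\end{proof}

\begin{proof}[Proof of Theorem \ref{designs}]
The condition is clearly necessary. Conversely, a division into groups defines an $m$-regular bipartite multigraph between $V(H)$ and $V$. By K\"onig's theorem this is a union of $m$ perfect matchings, which form a regular arrangement. Note that $m\ge(n-1)/\Delta$.

Call a vertex of $H$ \emph{rare} if at most $4K$ vertices have its degree. Among regular arrangements, take one that minimises the sum over columns of the squared number of rare vertices placed there. Applying Lemma \ref{zerosum} to two columns as in section 4.1, each column carries $O(m/n+1)=o(m)$ rare vertices.

Now select any $K$ edges. The guests are isomorphic, so we may reassign the $m$ bijections among them. Go through the guests that have selected edges. Give each an unused bijection whose rare vertices avoid the columns of the selected vertices already placed. Then permute vertices of equal degree, so that its other selected vertices also avoid those columns. The arrangement is still regular, and it separates the selected edges, so Theorem \ref{graphs} applies.
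\end{proof}

\begin{proof}[Proof of Theorem \ref{trees}]
A tight tree with fewer than $n$ vertices has a vertex of degree $1$ and, after padding, a vertex of degree $0$. By Theorem \ref{main}(ii), it suffices to show that a tight tree with $k$ edges has at least $k/4$ private pairs. This is clear if $k=1$.

Regard each edge after the first as a child of an earlier edge that contains its $r-1$ old vertices. At least $k/2$ edges have at most one child. Let $e$ be one of them, other than the first edge, and let $v$ be its new vertex. If $e$ has no child, or its child omits $v$, then $v$ has degree $1$ and so lies in a private pair. Otherwise the child omits some other vertex $u$ of $e$. Every edge other than $e$ that contains $v$ is this child or one of its descendants, and so omits $u$. Thus $\{u,v\}$ is private. Different edges give different pairs, so there are at least $\max(1,k/2-1)\ge k/4$ private pairs.
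\end{proof}

\end{document}
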